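# The Weinstein–Fukaya (∞,2)-category of monotone symplectic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ma'u, Wehrheim and Woodward asked for a chain-level 2-category whose objects are monotone symplectic manifolds and whose morphism categories are the extended Fukaya categories of Lagrangian correspondences. We construct one over $\mathbb F_2$, with all higher coherences. It has a dg model in which composition is strictly associative and the interchange law holds strictly. The diagonals are units, all 1-morphisms have adjoints, and the extended Fukaya category becomes a functor of $(\infty,2)$-categories.

## 1. Introduction

### 1.1 The problem and previous results

Wehrheim and Woodward [WW2] constructed a 2-category $\mathrm{Floer}^\#$. Its objects are monotone symplectic manifolds, its 1-morphisms are sequences of Lagrangian correspondences, and its 2-morphisms are quilted Floer cohomology classes. The best chain-level results I know are the following.

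- Using Ma'u's gluing theorem [M], Ma'u, Wehrheim and Woodward [MWW] constructed extended Fukaya categories $\mathrm{Fuk}^\#(M,N)$ and $A_\infty$ functors
$$\mathrm{Fuk}^\#(M,N)\to \mathrm{Func}(\mathrm{Fuk}^\#(M),\mathrm{Fuk}^\#(N)),$$
where $\mathrm{Fuk}^\#(M)=\mathrm{Fuk}^\#(\mathrm{pt},M)$. They showed that the functors of two correspondences with embedded composition compose correctly up to homotopy.
- Fukaya [F] constructed composition bifunctors for unobstructed immersed correspondences between arbitrary closed symplectic manifolds. He proved that they are associative up to homotopy equivalence.
- Bottman and collaborators proposed a fully coherent structure based on 2-associahedra [B, AB, BW]. The algebraic framework exists. The construction needs the analysis of colliding seams and is announced in [BW] as future work.

The introduction of [MWW] states the problem: "A complete chain-level version of the earlier work is still missing. Namely, one would like to construct a Weinstein-Fukaya $A_\infty$ 2-category whose objects are symplectic manifolds and morphism categories are the extended Fukaya categories of correspondences." It also asks for a chain-level categorification functor.

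### 1.2 Results

We work over $\mathbb F_2$ without gradings. A *complex* is a vector space with a square-zero endomorphism, and a *dg category* is a category enriched in complexes.

Fix $\tau>0$ and the following data.

- A set $X$ of closed connected symplectic manifolds, containing the point. Each has $[\omega]=\tau c_1$, finite fundamental group, and minimal Chern number at least 2.
- A set $\mathcal L$ of closed, oriented, monotone Lagrangian correspondences $L\subset M^-\times N$ between them, of minimal Maslov number at least 3. It contains the diagonals $\Delta_M$ and is closed under transposition $L\mapsto L^t$. One may take all such correspondences.

These hypotheses give the area–index relation for quilts and make quilted Floer cohomology well defined [WW1, WW3]. A *word* is a **nonempty** composable sequence of elements of $\mathcal L$.

**Theorem A.** *There are dg categories $\mathcal C(M,N)$, whose objects are the words from $M$ to $N$, and dg functors*
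$$\#:\mathcal C(M,N)\otimes\mathcal C(N,P)\to\mathcal C(M,P),$$
*given on objects by concatenation, with the following properties.*

1. *The operation $\#$ is strictly associative. On cohomology, composition and $\#$ are the two compositions of $\mathrm{Floer}^\#$.*
2. *$\mathcal C(M,N)$ is quasi-equivalent to $\mathrm{Fuk}^\#(M,N)$.*
3. *The functors $\Delta_M\#-$ and $-\#\Delta_N$ are quasi-equivalences. For every word $a$ we have $\Delta_Ma\cong a\cong a\Delta_N$ in cohomology.*
4. *The structure is independent of choices, up to a zigzag of quasi-equivalences that commute strictly with $\#$.*

**Theorem B.** *The structure $(\mathcal C,\#)$ extends, essentially uniquely, to a unital ∞-category $\mathbf{Symp}^\#$ enriched in dg categories. Its identity 1-morphisms are the diagonals. Moreover:*

1. *Every word has its transpose as both a left and a right adjoint.*
2. *If $L_{01}\circ L_{12}$ is embedded and lies in $\mathcal L$, it is equivalent to the composite of $L_{01}$ and $L_{12}$.*
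3. *The assignment $M\mapsto\mathrm{Fuk}^\#(M)$ extends to an enriched functor from $\mathbf{Symp}^\#$ to dg categories. It lifts the categorification functor of [WW2].*

**Corollary C.** *The category $\mathrm{Fuk}^\#(M,M)$ is monoidal, with all higher coherences, and acts on $\mathrm{Fuk}^\#(M)$. The complex $CF(\Delta_M,\Delta_M)$ is an $E_2$-algebra with an $E_2$-map to the Hochschild cochains of $\mathrm{Fuk}^\#(M)$. For every $L$ from $M$ to $N$, the word $LL^t$ is a coherently associative algebra in $\mathrm{Fuk}^\#(M,M)$.*

**Scope.** We interpret "$A_\infty$ 2-category" as an ∞-category enriched in dg categories. We do not treat signs, or the non-monotone, unextended category proposed in [BW]. The functor in B(3) and the functor of [MWW] lift the same cohomological functor, but we do not compare them at chain level.

### 1.3 Method

The key idea of [M] is to replace the natural family of quilted disks by one built inductively from its boundary. All strips have width one, and the only degenerations are stretching necks. We apply this idea to all planar string diagrams at once. Two observations make this work.

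First, if empty words are forbidden, every string diagram is connected. All patches of the associated quilt are then disks, so families of quilts can always be extended.

Second, we parametrize the families by the cubes of the Boardman–Vogt resolution [BV]. At most one neck breaks at each facet, so fiber products and colliding seams never occur. The resulting operations can be rectified by an explicit formula, a linear version of the rectification in [BV].

The idea of keeping composition strict and weakening only the units comes from Simpson's conjecture and the work of Kock [K] and Henry [He]. The usefulness of disk patches was observed in [MWW].

## 2. Diagrams and trees

A *colour* is a pair $c=(a,b)$ of words with the same source and the same target.

A *diagram* is a finite directed graph embedded in the oriented sphere $\mathbb R^2\cup\{\infty\}$, with $\infty$ as a vertex. Its edges are called *strands*, and its vertices other than $\infty$ are called *boxes*. Each complementary region is labelled by a manifold in $X$. Each strand is labelled by a correspondence in $\mathcal L$ from the region on its left to the region on its right. We require:

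- **(D1)** At every vertex, the incoming half-strands form a nonempty interval in the cyclic order, and so do the outgoing ones.
- **(D2)** Every directed cycle passes through $\infty$.

Diagrams are taken up to orientation-preserving homeomorphisms preserving all this structure. One should picture the strands as running upwards.

A box has colour $(a,b)$, where $a$ and $b$ are read from left to right on its incoming and outgoing strands. The *output colour* of the diagram is read on the strands leaving and entering $\infty$, in that order.

Following strands backwards from any box leads to $\infty$, by (D1) and (D2). Hence **every diagram is connected, and all its regions are disks**. An automorphism fixes the first strand leaving $\infty$. By connectedness it fixes every strand and box.

Suppose a box $v$ of $D$ has the output colour of $D'$. To *substitute* $D'$ for $v$, remove small disks around $v$ and around $\infty\in D'$, and glue so that the words match. No closed strand arises, because no strand of $D$ joins $v$ to itself. Condition (D1) is unchanged. A directed cycle avoiding $\infty$ would either lie inside $D'$ or collapse to a closed directed walk in $D$ avoiding $\infty$. Both are impossible, so the result is a diagram. Substitution is associative, and substitutions at different boxes commute.

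We use four kinds of diagram:

- $E_a$ has no box and consists of parallel strands spelling $a$.
- $I_c$ has one box of colour $c$, and every strand meets it. It is the unit for substitution.
- $V$ has a box of colour $(a,b)$ below one of colour $(b,b')$. Its output is $(a,b')$.
- $H$ has a box of colour $(a,b)$ to the left of one of colour $(a',b')$. Its output is $(aa',bb')$.

With the evident matching of boxes, the following are equalities of diagrams:
$$
\begin{gathered}
V(V,I)=V(I,V),\qquad V(E,I)=I=V(I,E),\\
H(H,I)=H(I,H),\qquad H(E_a,E_b)=E_{ab},\qquad H(V,V)=V(H,H).
\end{gathered}\tag{1}
$$

A *tree* is defined recursively. It is a diagram, called its *root*, together with a choice at each box of either a *leaf* or a tree whose root has the colour of that box as output. An attachment of the second kind is an *edge*. Trees are finite and have no nontrivial automorphisms.

Write $E(T)$ for the set of all edges of $T$. Performing all the substitutions gives a diagram $|T|$, whose boxes are the leaves of $T$. For $e\in E(T)$:

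- $T/e$ is obtained by performing the substitution at $e$;
- $T^e$ is the part of $T$ above $e$;
- $T_e$ is the remaining part, in which $e$ has become a leaf.

All three trees have fewer edges than $T$.

## 3. Families of quilts

### 3.1 Definitions

For each colour $c=(a,b)$ fix a regular Floer datum on the quilted cylinder with one strip of width one for each letter of $a$ and $b$. Such data exist by [WW1] and its corrigendum. Let $A(c)=CF(a,b)$ be the resulting complex, with differential $\partial$.

A *quilt of type $D$* consists of the following data.

1. A Riemann surface $S$ with embedded arcs, called *seams*, modelled on the complement of the vertices of $D$ with its strands. Each seam is the fixed set of an antiholomorphic involution of a neighbourhood. The seams cut $S$ into *patches*.
2. Disjoint holomorphic ends: $(-\infty,0]\times\mathbb R/k\mathbb Z$ at each box and $[0,\infty)\times\mathbb R/k\mathbb Z$ at $\infty$, where $k$ is the valence. On the ends the seams are the lines $t\in\mathbb Z$, numbered in a way fixed by the colour.
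3. On each patch, a domain-dependent compatible almost complex structure $J$ and a Hamiltonian-valued 1-form $K$. The form $K$ vanishes on vectors tangent to seams, and $(J,K)$ equals the Floer data on the ends.

An isomorphism of quilts preserves all these data. It is unique if it exists, since it is holomorphic and prescribed on the ends.

A *family* is a smooth bundle of quilts, with local trivializations that respect the seams and the end coordinates. All data, including the involutions, vary smoothly.

Gluing the output of $S'$ to an input of $S$ with a neck of length $\lambda$ gives a quilt $S\#_\lambda S'$. Its type is the substituted diagram.

### 3.2 Extending families

**Lemma 1.** *A family of quilts of type $D$, given outside a compact subset of $\mathbb R^n$, agrees outside a larger compact set with a family over all of $\mathbb R^n$.*

*Proof.* Suppose the family is given for $|p|>r$. Its structure group $G$ consists of the diffeomorphisms of $S$ that fix the ends pointwise and preserve each seam.

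Diffeomorphisms of an interval that fix its ends form a convex set, and collars and tubular neighbourhoods are unique up to contractible choice. So $G$ is weakly equivalent to its subgroup of diffeomorphisms that are the identity near the ends and seams. Since $D$ is connected, this subgroup is a product of groups of compactly supported diffeomorphisms of open disks. These are contractible by Smale's theorem [Sm]. Thus the bundle is trivial, and we may work on a fixed surface with fixed seams and ends.

For $|p|>r$ choose conformal metrics $g_p$ that are standard on the ends. By averaging and cutting off, make them invariant under the given involutions near the seams. By convexity, extend them to metrics for all $p$, standard on the ends and unchanged for $|p|\ge r+1$.

For $|p|\le r+2$, let $\sigma_p$ be reflection across the seams in the normal exponential coordinates of $g_p$. Let $\beta$ be a cutoff equal to 1 near the seams and supported in a thin neighbourhood of them. Replace $g_p$ by
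$$g_p+\tfrac12\beta\,(\sigma_p^*g_p-g_p).$$
The new metric is $\sigma_p$-invariant near the seams. Wherever $g_p$ was already invariant under a reflection, that reflection equals $\sigma_p$. So if the neighbourhood is thin enough, nothing changes on the ends or for $r+1\le|p|\le r+2$. This extends the complex structures and the involutions.

Finally, $K$ extends by convexity, and $J$ extends because the space of compatible almost complex structures is contractible. ∎

For $n=0$, the same construction shows that quilts of every type exist.

### 3.3 The analytic results we use

A *solution* in a family over $B$ is a pair $(p,u)$. Here $p\in B$, and $u$ is a finite-energy solution of $(du-X_K)^{0,1}=0$ on the patches of the quilt over $p$, satisfying the Lagrangian seam conditions. Its *dimension* is $\dim B+\operatorname{ind}D_u$, and it is *rigid* if this is zero. It is *regular* if the linearization, including variations of $p$, is surjective.

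A family is *regular* if all its solutions of dimension at most 1 are regular. It then has no solutions of negative dimension.

We use the following standard results.

**(T) Transversality** ([Se, (9k)]; [MWW, Theorem 1.4]). Let $U\subset B$ be open and relatively compact. A generic change of $K$, supported over $\overline U$ and off the ends, makes all solutions over $U$ regular.

**(C) Compactness** ([WW3, §3]; [MWW, §3]). Consider solutions with fixed asymptotics and index bounded above. Suppose their domains converge, possibly with necks stretching to infinity. Then their energy is bounded, and a subsequence converges to a configuration of solutions, Floer trajectories and bubbles. The index is additive. Each nonconstant trajectory contributes at least 1, and each bubble at least 2.

**(G) Gluing** ([M, Theorem 1(1),(3),(4) and §§5.3–5.7]; for arbitrary families, [MWW, §3]). Take two regular rigid solutions that match along an end. They are the limit of exactly one end of the one-dimensional moduli space of the glued family. All solutions sufficiently Gromov-close to the pair lie on this end and are regular. The same holds for a regular rigid solution and an index-one Floer trajectory.

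**(Q) Quilt invariants** ([WW3, §3]). A labelled quilted surface with one outgoing end, and arbitrary strip widths, induces a map on Floer cohomology. Up to the canonical isomorphisms for changes of widths and Floer data, this map is invariant under deformation. Gluing corresponds to composition, and a cylinder induces the identity.

Our parameter spaces $B$ will be cubes $[0,\infty]^n$ or associahedra with their gluing charts. Families are defined over the interior $B^\circ\cong\mathbb R^n$. Recursively, call a family *consistent* if each facet of $B$ is of one of two kinds.

- *Constant:* in a collar of the facet, the family is pulled back from a consistent family on the facet.
- *Broken:* the facet is a product $B'\times B''$. In a collar, the family is obtained by gluing consistent families over $B'$ and $B''$, with the neck length as collar coordinate.

Parts (b) and (c) of the next lemma are instances of [MWW, Theorems 1.4 and 1.5]. We include the proof because we also need (a).

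**Lemma 2.** *Let $\mathcal S$ be a consistent family over $B$, and suppose the families occurring on its proper faces are regular.*

(a) *Outside a compact subset of $B^\circ$, all solutions of dimension at most 1 are regular.*

(b) *$\mathcal S$ can be made regular by changing $K$ over a compact subset of $B^\circ$.*

(c) *If $\mathcal S$ is regular, it has finitely many rigid solutions. Their count is a multilinear map $m_{\mathcal S}$ satisfying*
$$\partial m_{\mathcal S}+m_{\mathcal S}\partial=\sum_{\text{constant facets}}m_{\mathcal S'}+\sum_{\text{broken facets}}m_{\mathcal S'}\circ m_{\mathcal S''}.$$

*Proof.* Take a sequence of solutions of dimension at most 1. After passing to a subsequence, the asymptotics are fixed and the parameters converge to an interior point of a face of codimension $k\ge0$. By (C), we may also assume that the dimension is a constant $\delta\le 1$ and that the solutions converge. The limit consists of solutions $v_i$ in the families of that face, $t$ nonconstant trajectories, and $s$ bubbles. Additivity of the index gives
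$$\delta\ \ge\ k+t+2s+\sum_i\dim v_i.\tag{2}$$

If $k\ge1$, every $\dim v_i$ is nonnegative by hypothesis. Then $\delta=k=1$, $t=s=0$, and the $v_i$ are rigid. At a constant facet, the solutions in the sequence are eventually pulled back from a regular family. At a broken facet, they are eventually regular by (G). So no sequence of non-regular solutions of dimension at most 1 approaches $\partial B$. This proves (a), and (b) follows from (T).

If $\mathcal S$ is regular, the terms of (2) are nonnegative for $k=0$ too. Taking $\delta=0$ gives finiteness. Taking $\delta=1$ shows that each end of the one-dimensional moduli space involves either one trajectory or one facet. Each such configuration occurs exactly once, by (G) or by the product structure at a constant facet. Counting ends modulo 2 gives (c). ∎

## 4. Operations indexed by trees

**Proposition 3.** *For each tree $T$ there are a regular family $\mathcal S_T$ of type $|T|$ over $(0,\infty)^{E(T)}$ and a number $\rho_T>1$ such that, for every edge $e$,*
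$$\mathcal S_T(\lambda)=\mathcal S_{T/e}(\lambda)\quad\text{if }\lambda_e<1/\rho_T,\tag{3}$$
$$\mathcal S_T(\lambda)=\mathcal S_{T_e}(\lambda)\,\#_{\lambda_e}\,\mathcal S_{T^e}(\lambda)\quad\text{if }\lambda_e>\rho_T.\tag{4}$$
*On the right, $\lambda$ is restricted to the relevant edges. We can take $\mathcal S_{I_c}$ to be the translation-invariant cylinder. Choices already made on a set of trees closed under $T\mapsto T/e,\,T_e,\,T^e$ can be kept.*

*Proof.* We use induction on the number of edges. If there are none, choose any regular quilt. The cylinder is regular because the Floer datum is.

For general $T$, choose $\rho$ larger than the constants of the finitely many trees $T/e$, $T_e$ and $T^e$. The right sides of (3) and (4) define families on the open sets $\{\lambda_e<1/\rho\}$ and $\{\lambda_e>\rho\}$. For $e\ne f$, the inductive hypothesis identifies them on overlaps:

- If $\lambda_e$ and $\lambda_f$ are small, both families are $\mathcal S_{T/e/f}$.
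- If $\lambda_e$ is large and $\lambda_f$ is small, both are the gluing of the two parts of $T/f$ at $e$.
- If both are large, both are the gluing of the three parts of $T$ at $e$ and $f$.

Isomorphisms of quilts are unique, so these identifications satisfy the cocycle condition. We obtain a family outside the compact set $[1/\rho,\rho]^{E(T)}$. Extend it by Lemma 1 and make it regular by Lemma 2(b). Both steps change it only over a compact set, so (3) and (4) hold for large enough $\rho_T$. ∎

Let $c$ be the output colour of $T$, and let $c_l$ be the colour of the leaf $l$. Counting rigid solutions defines
$$m_T:\bigotimes_{l}A(c_l)\to A(c).$$
An empty tensor product is $\mathbb F_2$. Lemma 2(c) gives
$$\partial m_T+m_T\partial=\sum_{e\in E(T)}\big(m_{T/e}+m_{T_e}\circ_e m_{T^e}\big).\tag{5}$$
The rigid solutions on a translation-invariant cylinder are the constant trajectories, so $m_{I_c}=\mathrm{id}$.

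## 5. Rectification and proof of A(1)

Define
$$R(c)=\bigoplus_{T\text{ with output }c}\ \bigotimes_{l\text{ leaf of }T}A(c_l).$$
Write $[T;x]$ for the tensor $x$ in the summand of $T$. Put $d=d_0+d_1+d_2$, where
$$d_0[T;x]=[T;\partial x],\qquad d_1[T;x]=\sum_e[T/e;x],\qquad d_2[T;x]=\sum_e[T_e;m_{T^e}x].$$
In the last sum, $m_{T^e}$ is applied to the tensor factors above $e$.

**Lemma 4.** *We have $d^2=0$. The maps*
$$\iota(x)=[I_c;x],\qquad \pi[T;x]=m_T(x)$$
*are mutually inverse homotopy equivalences between $A(c)$ and $R(c)$.*

*Proof.* The sums $d_0^2$, $d_0d_1+d_1d_0$ and $d_1^2$ vanish modulo 2. Every other term of $d^2[T;x]$ involves a cut. The following terms occur twice and cancel:

- a cut at $e$, with $\partial$ applied at a leaf not above $e$;
- a cut at $e$, with the contraction of an edge not above $e$;
- cuts at two edges, neither of which is above the other.

What remains is $\sum_e[T_e;\,n_{T^e}x]$, where
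$$n_U=\partial m_U+m_U\partial+\sum_{f\in E(U)}\big(m_{U/f}+m_{U_f}\circ_f m_{U^f}\big).$$
Each $n_U$ is zero by (5).

The map $\iota$ is a chain map because $I_c$ has no edges. Equation (5) says exactly that $\pi$ is a chain map. Also $\pi\iota=m_{I_c}=\mathrm{id}$.

Let $\widehat T$ be $T$ attached by a new edge to a new root $I_c$, and put $h[T;x]=[\widehat T;x]$. Contracting the new edge gives $[T;x]$, and cutting it gives $\iota\pi[T;x]$. The other terms of $dh$ are those of $hd$. Hence
$$dh+hd=\mathrm{id}+\iota\pi.\tag{6}$$
∎

A diagram $D$ with $n$ boxes acts on $R$ by
$$D\big([T_1;x_1],\dots,[T_n;x_n]\big)=[T;\,x_1\otimes\dots\otimes x_n].$$
Here the root of $T$ is obtained by substituting the roots of the $T_i$ into $D$, and everything attached to those roots is kept.

The set $E(T)$ is the disjoint union of the sets $E(T_i)$, so this action is a chain map. It respects substitution strictly, because substitution is associative. The diagram $I_c$ acts as the identity.

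Define $\mathcal C(M,N)$ by $\hom(a,b)=R(a,b)$, with composition $V$ and identities $E_a$. Define $\#$ on morphisms by $H$. The identities (1) say that $\mathcal C(M,N)$ is a dg category and that $\#$ is a strictly associative dg functor.

Finally,
$$\pi\,D(\iota x_1,\dots,\iota x_n)=m_D(x_1,\dots,x_n).\tag{7}$$
So on cohomology each diagram acts by its quilt invariant. For $E$, $V$ and $H$ these invariants are the identity 2-morphisms and the two compositions of $\mathrm{Floer}^\#$ [WW2]. This proves A(1).

## 6. The morphism categories: proof of A(2)

Fix $M$ and $N$. Let $\mathcal R^n$ be the moduli space of disks with $n+1$ boundary punctures. It is compactified to the associahedron $\overline{\mathcal R}{}^n$, with gluing charts that are associative near the corners [Se, (9f)–(9g)].

An *associahedral system* assigns a regular family over $\mathcal R^n$ to each sequence of words $a_0,\dots,a_n$ from $M$ to $N$, for $n\ge2$. The type of this family is the vertical stack of $n$ boxes. Near each facet, it is obtained by gluing smaller members of the system.

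The counts $\mu^n$ of such a system, with $\mu^1=\partial$, define an $A_\infty$ category. The category $\mathrm{Fuk}^\#(M,N)$ is defined in this way, using doubled disks with strips inserted ([M, §1.2]; [MWW]).

Any two systems give quasi-equivalent categories, by the argument of [Se, (10a)]. Take two copies of every word and use one system on each copy. Extend to mixed sequences by induction on $n$, using Lemmas 1 and 2. The resulting category contains both categories as full subcategories. By (Q), the two copies of a word are isomorphic in cohomology, so both inclusions are quasi-equivalences.

It therefore suffices to treat one convenient system. Fix $a_0,\dots,a_n$. Regard each stable planar tree with $n$ leaves as a tree in the sense of §2, by labelling its vertices with vertical stacks of boxes.

**Lemma 5.** *There is an associahedral system with $\mu^n=\sum_{T\ \mathrm{binary}}m_T$ for all $n\ge2$.*

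*Proof.* Edges of planar trees, and facets of $\overline{\mathcal R}{}^n$, are indexed by *brackets*: intervals in $\{1,\dots,n\}$ with between 2 and $n-1$ elements. Let $\mathcal T^n\subset[0,\infty)^{\{\text{brackets}\}}$ consist of the points whose support is the edge set of a tree.

The families $\mathcal S_T$ assign a quilt to each point of $\mathcal T^n$. By (3), near a point with support $E(T)$ this quilt is $\mathcal S_T(\lambda|_{E(T)})$. So any map $\ell:\mathcal R^n\to\mathcal T^n$ with smooth coordinates gives a smooth family over $\mathcal R^n$.

*Construction of $\ell$.* We use induction on $n$. For $n=2$ both spaces are points. In the gluing chart $(r',r'',\lambda)$ at the facet $e$, set $\ell_e=\lambda$. Take the coordinates compatible with $e$ from $\ell(r')$ and $\ell(r'')$, and set the rest to zero. By induction and associativity of the charts, these definitions agree on overlaps sufficiently near the boundary. Multiply by a cutoff function to extend $\ell$ over $\mathcal R^n$. By (4), the resulting family is given by gluing near the boundary.

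*Regularity.* By Lemma 2(a), regularity can fail only over a compact set. Choose a smooth compactly supported function $\chi\ge0$ that is positive on this set. Replace each $\ell_e$ by $\exp(t_e\chi)\ell_e$, with real parameters $t_e$. At points where $\chi=0$, nothing changes to first order.

Where $\chi>0$, the family parametrized by $(r,t)$ is locally the pullback of some $\mathcal S_T$ by a submersion. Since $|E(T)|\le n-2$, a solution of dimension at most 1 over $\mathcal R^n$ has dimension at most 1 in $\mathcal S_T$, and is regular there. By Sard's theorem, the family over $\mathcal R^n$ is regular for generic $t$.

*The count.* A rigid solution over $\mathcal R^n$ has index $2-n$. The corresponding solution in $\mathcal S_T$ has nonnegative dimension, so $T$ is binary and that solution is rigid. Regularity over $\mathcal R^n$ then says that its parameter is a regular value of $\ell$.

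It remains to show that, for binary $T$, the map
$$\ell:\ell^{-1}\big((0,\infty)^{E(T)}\big)\to(0,\infty)^{E(T)}$$
is proper and has degree one modulo 2. The coordinates of $\ell$ extend continuously to functions $\overline{\mathcal R}{}^n\to[0,\infty]$, and $\ell_e=\infty$ exactly on the facet $e$. This gives properness. It also shows that a point with all coordinates large has all its preimages near the vertex $T$. There $\ell$ is the gluing chart, so there is exactly one preimage. ∎

For this system we now write down an $A_\infty$ functor $F$ to $\mathcal C(M,N)$ that is the identity on objects. Put $F^1=\iota$. For $n\ge2$ and $x=x_1\otimes\dots\otimes x_n$, put
$$Z^n(x)=\sum_{T\ \mathrm{binary}}[T;x],\qquad F^n=hZ^n.$$
Decomposing a binary tree at its root gives
$$Z^n=\sum_{i+j=n}V(F^i,F^j).$$
Lemma 5 gives $\pi Z^n=\mu^n$.

In $dZ^n$ the contraction terms cancel, because a tree with one ternary vertex and all others binary has exactly two binary refinements. The remaining terms are
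$$dZ^n=\sum_{k=1}^{n-1}\sum Z^{n-k+1}(\dots,\mu^k(\dots),\dots),$$
where the inner sum runs over the positions of $\mu^k$. Applying (6) to $Z^n$ now gives
$$dF^n+\sum_{i+j=n}V(F^i,F^j)=\sum_{k=1}^{n}\sum F^{n-k+1}(\dots,\mu^k(\dots),\dots).$$
This is the $A_\infty$ functor equation. Since $F^1$ is a quasi-isomorphism by Lemma 4, A(2) follows.

## 7. Diagonals and independence of choices

The statements about diagonals concern cohomology only. By (7), we may check them with quilt invariants.

**Lemma 6.** *Mark some seams labelled by diagonals in a quilted surface, leaving an unmarked seam on every end. Erasing the marked seams identifies the Floer cohomology groups at the ends, in a way that depends only on the marked end. It does not change the quilt invariant.*

*Proof.* On each erased end, give each strip the total width of the strips merged into it, and choose a regular Floer datum. Restrict this datum to the original strips. Choose perturbation data that are smooth across the marked seams, and achieve regularity by perturbing away from them. By (Q), we may compute with these choices.

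Two $W^{1,p}$ maps satisfying a diagonal seam condition are the same as one $W^{1,p}$ map on the union of their domains. By elliptic regularity, the moduli spaces before and after erasing coincide. So do their linearized operators. The same holds for generators and trajectories at the ends. ∎

Below we mark only the diagonal letters that are explicitly displayed.

**Proof of A(3).** The map $HF(a,b)\to HF(\Delta a,\Delta b)$ is the invariant of $H(E_\Delta,I_{(a,b)})$. Erasing the diagonal gives a cylinder, so this map is an isomorphism.

Lemma 6 also identifies all Floer groups between the objects $\Delta a$, $a$ and $a\Delta$ with $HF(a,a)$, compatibly with composition and identities. The elements corresponding to $1_a$ are therefore isomorphisms between these objects. Thus $\Delta\#-$ is cohomologically fully faithful and essentially surjective. The argument for $-\#\Delta$ is the same. ∎

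**Proof of A(4).** Given two sets of choices, take two copies of each element of $\mathcal L$. On colours and trees labelled entirely in the $i$-th copy, use the $i$-th choices. Extend to all colours and trees by Proposition 3. This gives a structure $\mathcal C_{12}$ and inclusions
$$\mathcal C_1\to\mathcal C_{12}\leftarrow\mathcal C_2$$
that commute strictly with all operations. They commute with $\iota$, so they are quasi-isomorphisms on morphism complexes. By (Q), any two copies of a word are isomorphic in cohomology. So both inclusions are quasi-equivalences. ∎

**Lemma 7.** *For $L\in\mathcal L$ from $M$ to $N$, there are classes $\eta\in HF(\Delta_M,LL^t)$ and $\epsilon\in HF(L^tL,\Delta_N)$ for which both composites*
$$\Delta_ML\xrightarrow{\eta\#1}LL^tL\xrightarrow{1\#\epsilon}L\Delta_N,\qquad L^t\Delta_M\xrightarrow{1\#\eta}L^tLL^t\xrightarrow{\epsilon\#1}\Delta_NL^t$$
*are isomorphisms.*

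*Proof.* A seam labelled $L^t$ is the same as an oppositely directed seam labelled $L$. So erasing the diagonal identifies each of the two groups with $HF(L,L)$. Let $\eta$ and $\epsilon$ correspond to $1_L$, the invariant of the sphere with one end and one seam.

In the diagram for the first composite, erase the diagonals and glue this sphere into both boxes. The result is again a sphere with one end and one seam. By (Q) and Lemma 6, the composite corresponds to $1_L$. It is therefore an isomorphism, as in the proof of A(3). The second composite corresponds in the same way to $1_{L^t}$. ∎

## 8. Proofs of Theorem B and Corollary C

Let $\mathcal D$ be the derived ∞-category of complexes, that is, of dg modules over $\mathbb F_2[u^{\pm1}]$ with $|u|=1$. Let $\mathcal V$ be the ∞-category of small $\mathcal D$-enriched ∞-categories [GH]. This is our ∞-category of dg categories, and it is presentably symmetric monoidal.

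Tensor products of complexes preserve quasi-isomorphisms. So strict dg categories map to $\mathcal V$ by a symmetric monoidal functor, which preserves coproducts and inverts quasi-equivalences. Homotopy classes of maps from the unit of $\mathcal V$ to a dg category are the isomorphism classes of objects in its cohomology category.

A $\mathcal V$-enriched ∞-category with object set $X$ is presented by a unital algebra in the monoidal ∞-category of $X\times X$ matrices with entries in $\mathcal V$ [GH, Hi]. By A(1), $(\mathcal C,\#)$ is a nonunital algebra there. We use the following theorem.

**Theorem** (Lurie [L, §5.4.3]). *Let $Q$ be a nonunital associative algebra in a monoidal ∞-category. Call a map $\mathbf 1\to Q$ a quasi-unit if left and right multiplication by it are homotopic to the identity. Forgetting the unit is an equivalence from unital algebras to nonunital algebras that admit a quasi-unit, with the maps that preserve quasi-units.*

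**Units.** The diagonals define a map $\mathbf 1\to\mathcal C$. On the entry $\mathcal C(M,N)$, left multiplication by this map is $\Lambda=\Delta_M\#-$. By A(3), $\Lambda$ is invertible in the homotopy category of $\mathcal V$. Also $\Delta_M\Delta_M\cong\Delta_M$ by A(3), so associativity gives
$$\Lambda^2=(\Delta_M\Delta_M)\#-\ \simeq\ \Lambda.$$
An invertible idempotent is the identity, so $\Lambda\simeq\mathrm{id}$. The same argument applies on the right. Since $X$ is a set, these entrywise homotopies show that the diagonals form a quasi-unit.

Lurie's theorem now gives $\mathbf{Symp}^\#$ and its essential uniqueness. The maps in A(4) preserve quasi-units, so $\mathbf{Symp}^\#$ is independent of choices up to equivalence.

**B(1).** We work in the homotopy 2-category. For words $x$ and $y$, the classes $\eta$ and $\epsilon$ give natural maps in both directions between $\mathrm{Hom}(xL,y)$ and $\mathrm{Hom}(x,yL^t)$. Their two composites are induced by the isomorphisms of Lemma 7, so both maps are bijections. Hence $\eta$ is the unit of an adjunction between $L$ and $L^t$. Applying this to $L^t$ gives the adjunction on the other side. Adjunctions compose, so the claim holds for all words.

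**B(2).** By [WW2, Theorem 7.4], an embedded composition $L_{01}\circ L_{12}$ satisfying our hypotheses is isomorphic to the word $L_{01}L_{12}$ in the cohomology category. By A(1), they are therefore equivalent in $\mathcal C$.

**B(3).** Take the enriched functor $\mathbf{Symp}^\#\to\mathcal V$ corepresented by the point [Hi]. It sends $M$ to $\mathcal C(\mathrm{pt},M)\simeq\mathrm{Fuk}^\#(M)$ and acts on morphisms by $a\mapsto-\#a$. By A(1), on cohomology it is $\mathrm{Floer}^\#(\mathrm{pt},-)$, which is the categorification functor of [WW2]. ∎

**Proof of Corollary C.** The endomorphism object $\mathcal C(M,M)$ is an algebra in $\mathcal V$, and $\mathcal C(\mathrm{pt},M)$ is a right module over it. So there is a monoidal functor from $\mathcal C(M,M)$ to the endofunctors of $\mathcal C(\mathrm{pt},M)$, composed in diagrammatic order.

The endomorphisms of the unit of a monoidal $\mathcal D$-category form an $E_2$-algebra, functorially [GH, §6.3]. In the source this algebra is $R(\Delta_M,\Delta_M)\simeq CF(\Delta_M,\Delta_M)$. In the target it is the endomorphism complex of the identity functor, which is the Hochschild cochain complex.

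Finally, an adjunction in the homotopy 2-category of an $(\infty,2)$-category extends to a homotopy coherent adjunction, and so determines a coherent monad [RV]. By B(1), this applies to $LL^t$. ∎
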